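\documentclass[a4paper]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{booktabs}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Eis}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\mathbf{e}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Deformations of Ball Quotients\\ and Moduli of Cubic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
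\maketitle

\begin{abstract}
We study complex hyperbolic metrics on a ball quotient of dimension $n\geq 3$ whose cone angles along the mirrors are allowed to vary. We prove that the small changes of angle that occur fill out a linear space, and that every reflective modular form of weight $-1-n$ gives an element of this space. For the Picard modular groups over the Eisenstein integers the space is a line if $n\leq 8$ and zero otherwise. For Kondo's ball quotient of plane quartics it is zero. For cubic surfaces we follow the deformation until the angle along the Eckardt divisor is $2\pi/3$. The result is a second uniformization of the moduli space of cubic surfaces by the complex ball.
\end{abstract}

\section{Introduction}

Several classical moduli spaces are open subsets of ball quotients. Allcock, Carlson and Toledo \cite{ACT} proved this for cubic surfaces and Kondo \cite{Kondo} for plane quartics. The real forms of these period maps give the hyperbolic structures on real moduli spaces found in \cite{ACTreal} and by Heckman and Rieken \cite{HR}. In each case one obtains a single metric. The other constructions known for cubic surfaces \cite{DGK,Doran} lead to commensurable ball quotients, see \cite{CGH}.

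By contrast, the metrics of Deligne and Mostow \cite{DM} on moduli of points on the line come in families. The parameters are cone angles \cite{Thurston}, and the ball quotients occur for special values. Couwenberg, Heckman and Looijenga \cite{CHL} obtain such families by deforming projective space along the mirrors of a finite reflection group. There is a toric analogue \cite{Shen}, and Deraux \cite{Deraux} obtains ball quotients by changing the angles on a quotient of an abelian surface. In this article we take a ball quotient itself as the starting point, and ask when it moves in a family.

Let $V$ be a complex vector space with a Hermitian form $h$ of signature $(n,1)$, linear in the first argument. Throughout we assume that $n\geq 3$. Let $\Gamma<PU(V)$ be a lattice, acting on the ball
\[ \B=\mathbb{P}\{z\in V \ ; \ h(z,z)<0\}. \]
A mirror is the fixed hypersurface $H$ of a complex reflection in $\Gamma$, and $m_H\geq2$ is the order of its pointwise stabilizer. We write $\Hc$ for the union of the mirrors and $\B^\circ=\B-\Hc$. A weight is a $\Gamma$-invariant real function $H\mapsto\kappa_H$ on the set of mirrors. The weights form a vector space of finite dimension.

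A \emph{cone metric} of weight $\kappa$, with all $\kappa_H<1$, is a $\Gamma$-invariant K\"ahler metric on $\B^\circ$ that is locally isomorphic to $\B$ and behaves as follows at each smooth point of $\Hc$. There are local coordinates, with the mirror $H$ given by $x_1=0$, in which a developing map to the unit ball reads
\begin{equation}\label{cone}
(x_1^{1-\kappa_H},x_2,\ldots,x_n).
\end{equation}
On $\Gamma\backslash\B$ the cone angle along $H$ is then $2\pi(1-\kappa_H)/m_H$. Our first result says that the existence problem for these metrics is linear.

\begin{thm}\label{linear}
There is a linear space $K(\Gamma)$ of weights such that the weight of every cone metric lies in $K(\Gamma)$, and every sufficiently small element of $K(\Gamma)$ is the weight of a unique cone metric.
\end{thm}

Now let $\Lambda\subset V$ be a lattice over the integers of an imaginary quadratic field on which $Q(\lambda)=h(\lambda,\lambda)$ is integral. Let $\Lambda'$ be its dual for the even form $2\Real h$. Let $f$ be a weakly holomorphic modular form for the dual Weil representation of $\Lambda'/\Lambda$, with real Fourier coefficients $c(\lambda,m)$. Let $\Gamma$ be the image of a subgroup of finite index in $U(\Lambda)$ that fixes $f$. We call $f$ reflective if $\lambda^\perp$ is a mirror whenever $Q(\lambda)>0$ and $c(\lambda,-Q(\lambda))\neq0$.

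\begin{thm}\label{lift}
If $f$ is reflective of weight $-1-n$, then $K(\Gamma)$ contains the weight
\[ \kappa_H=\sum_{\lambda\in\Lambda',\ \lambda^\perp=H} Q(\lambda)\,c(\lambda,-Q(\lambda)). \]
\end{thm}

The weight of $f$ is two less than the weight that produces Borcherds products on the ball, as in \cite{AF}. Together with a necessary condition at the cusps this determines $K(\Gamma)$ in the following cases. We write $\Eis=\Z[e^{2\pi i/3}]$ for the Eisenstein integers.

\begin{thm}\label{examples}
For the Picard modular group $PU(n,1;\Eis)$ the space $K(\Gamma)$ is a line if $3\leq n\leq8$ and zero if $n\geq9$. On the moduli space of smooth plane quartics Kondo's metric is the only cone metric.
\end{thm}

The case $n=4$ is that of cubic surfaces. Here the deformation can be continued until the holonomy becomes a lattice again.

\begin{thm}\label{cubic}
Let $\M^\circ$ be the moduli space of smooth cubic surfaces without Eckardt points. For each $t\in[0,\frac13]$ it carries a complex hyperbolic metric with cone angle $\pi/3$ along the nodal divisor and $(1-t)\pi$ along the Eckardt divisor. For $t=0$ this is the metric of Allcock, Carlson and Toledo. For $t=\frac13$ the holonomy group is a lattice $\Gamma^\natural<PU(4,1)$, and the developing map induces an open embedding with dense image
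\[ \M^\circ\longrightarrow\Gamma^\natural\backslash\B. \]
\end{thm}

The deformed metrics are compatible with antiunitary involutions. They therefore give families of real hyperbolic structures on real moduli spaces as well, see Corollary \ref{real}.

\section{Dunkl forms}

We write $T$ and $\Omega$ for the holomorphic tangent and cotangent bundles, and $\e(x)=e^{2\pi ix}$. The traceless part of $S\in\Sym^2\Omega\otimes T$ is
\[ [S](\xi,\eta)=S(\xi,\eta)-\frac{a(\xi)\eta+a(\eta)\xi}{n+1}, \qquad a(\xi)=\tr S(\xi,\cdot). \]
Let $\phi$ be a local equation of a mirror $H$. Let $\nu$ be a holomorphic vector field which along $H$ is normal to $H$ and satisfies $d\phi(\nu)=1$. The polar part of $\omega_H=\phi^{-1}d\phi^2\otimes\nu$ does not depend on these choices. The following definition is modelled on the linear Dunkl forms of \cite{CHL}.

\begin{dfn}
A Dunkl form of weight $\kappa$ is a $\Gamma$-invariant traceless meromorphic section $A$ of $\Sym^2\Omega\otimes T$ on $\B$ such that $A-\sum_{H\ni z}\kappa_H[\omega_H]$ is holomorphic at $z$ for every $z\in\B$. We define $K(\Gamma)$ as the linear space of weights of Dunkl forms.
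\end{dfn}

By Hartogs' theorem it is enough to check this away from the singular points of $\Hc$. Let $D$ denote the flat connection of any affine chart of $\mathbb{P}V$. A projective change of chart alters $D$ by a tensor with zero traceless part. For a local biholomorphism $F$ to $\mathbb{P}V$ the Schwarzian derivative $[D-F^\ast D]$ is therefore well defined. It determines $F$ up to a projective transformation \cite{Yoshida}.

\begin{lem}\label{schwarzian}
The Schwarzian derivative of the developing map of a cone metric is a Dunkl form of the same weight.
\end{lem}
\begin{proof}
It is single valued, invariant and holomorphic on $\B^\circ$. By Equation \ref{cone} its polar part along $H$ is $\kappa_H[x_1^{-1}dx_1^2\otimes\partial_1]$. This is invariant under a reflection in $H$, so either $\kappa_H=0$ or $\partial_1$ is normal to $H$.
\end{proof}

\subsection{Expansion at a cusp}

Let $e\in V$ be an isotropic vector that represents a cusp of $\Gamma$. Choose an isotropic $e'$ with $h(e',e)=1$ and put $W=\{e,e'\}^\perp$. The points of $\B$ are $[e'+w-se]$ with $w\in W$ and $y=2\Real s-|w|^2>0$. The Heisenberg group acts by
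\[ (s,w)\mapsto(s+h(w,\lambda)+\tfrac12|\lambda|^2+ic,\ w+\lambda), \qquad \lambda\in W,\ c\in\mathbb{R}, \]
with derivative $u_\lambda(\xi)=\xi+h(dw(\xi),\lambda)\partial_s$. It meets $\Gamma$ in a cocompact subgroup. The vectors $\lambda$ that occur in $\Gamma$ form a lattice $L\subset W$, and the center is generated by some $s\mapsto s+i\ell$ with $\ell>0$. We put $q=e^{-2\pi s/\ell}$. For large $y$ the only mirrors are those through the cusp. They have equations $\alpha(w)=a$, with $\alpha$ running over finitely many pairwise nonproportional linear forms of norm one.

\begin{lem}\label{koecher}
A Dunkl form or an invariant holomorphic tensor field has an expansion $\sum_{j\geq0}\sigma_j(w)q^j$.
\end{lem}
\begin{proof}
The polar parts do not depend on $s$, so the Fourier coefficients $\sigma_j$ with $j\neq0$ are holomorphic on $W$. Filter the space of tensors so that the $u_\lambda$ act trivially on the graded pieces. In the first graded piece where $\sigma_j$ is nonzero the function $|\sigma_j|e^{-\pi j|w|^2/\ell}$ is $L$-periodic. For $j<0$ this contradicts Liouville's theorem.
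\end{proof}

The next proposition is used twice. For $p=2$ it expresses the known uniqueness of the projective structure of a ball quotient \cite{Klingler}. For $p=3$ it will give flatness.

\begin{prop}\label{vanishing}
Let $\sigma$ be an invariant holomorphic section of $\Omega^{\otimes p}\otimes T$ on $\B$, all of whose contractions are zero. If $p\leq n$ then $\sigma=0$. In particular a Dunkl form is determined by its weight.
\end{prop}
\begin{proof}
We first show that $\sigma$ is square integrable on $\Gamma\backslash\B$. At a cusp we have $\sigma_0(w+\lambda)=u_\lambda\sigma_0(w)$ for $\lambda\in L$. So $\sigma_0$ has polynomial growth and is a polynomial. The left side is holomorphic in $\lambda$ and the right side antiholomorphic, and $L$ is Zariski dense in the real vector space $W$. Hence $\sigma_0$ is constant and fixed by all $u_\lambda$ with $\lambda\in W$.

These $u_\lambda$ form the unipotent radical of the stabilizer of $\C\partial_s$ in $GL_n$. In an irreducible representation of highest weight $(a_1,\ldots,a_n)$ their invariants have weight $a_1$ for the scaling of $\partial_s$. For tensors with vanishing contractions $a_1=1$, so $\sigma_0\in(W^\ast)^{\otimes p}\otimes\partial_s$. This gives $|\sigma|^2=O(y^{p-2})$, which is integrable for the volume element $y^{-n-1}dy$.

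At the center of the unit ball the Christoffel symbols satisfy $\partial_{\bar j}\Gamma^k_{il}=\delta_{ij}\delta^k_l+\delta_{lj}\delta^k_i$. Let $\delta\sigma=\nabla_k\sigma^k$ be the divergence. Since $\sigma$ is holomorphic, $\bar\partial\delta\sigma$ is a curvature term. The upper index contributes $(n+1)\sigma$, where $T$ is identified with $\overline{\Omega}$ by the metric. Each lower index contributes $-\sigma$ and a contraction. Thus $\bar\partial\delta\sigma=(n+1-p)\sigma$. For a compactly supported function $\psi\geq0$ on $\Gamma\backslash\B$, integration by parts gives
\[ \int\psi^2\left(|\delta\sigma|^2+(n+1-p)|\sigma|^2\right)\leq C\int\psi\,|d\psi|\,|\sigma|\,|\delta\sigma|. \]
So $\int\psi^2|\sigma|^2\leq C'\int|d\psi|^2|\sigma|^2$. By completeness we can let $\psi\to1$ and $\sup|d\psi|\to0$, and we find $\sigma=0$.
\end{proof}

\subsection{A necessary condition}

For each direction $\alpha$ at a cusp, the mirrors $\alpha(w)=a$ give a periodic set of weighted points $a\in\C$. Let $\kappa_\alpha$ be their mean weight per unit area, and put
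\[ R(x)=\sum_\alpha\kappa_\alpha|\alpha(x)|^4, \qquad x\in W. \]

\begin{prop}\label{cusptest}
Let $A_0$ be the constant term of a Dunkl form of weight $\kappa$, and let $\bar A=dw\circ A_0$. Then $\bar A(\partial_s,\partial_s)=0$, the endomorphism $B=\bar A(\partial_s,\cdot)$ of $W$ is constant, and
\begin{equation}\label{residue}
R(x)=|x|^2\left(\frac{2}{n+1}\sum_\alpha\kappa_\alpha|\alpha(x)|^2-\frac{2}{\pi}h(Bx,x)\right).
\end{equation}
In particular the polynomial $R$ is divisible by $|x|^2$.
\end{prop}
\begin{proof}
Invariance says that $\bar A_{w+\lambda}(u_\lambda\xi,u_\lambda\eta)=\bar A_w(\xi,\eta)$ for $\lambda\in L$. The form $\bar A(\partial_s,\cdot)$ has no poles. So $\bar A(\partial_s,\partial_s)$ is a constant $c$, and $\bar A(\partial_s,x)$ is a holomorphic function of $w$ with periods $-h(x,\lambda)c$. Such a function is affine, while these periods are antilinear. Hence $c=0$ and $B$ is constant.

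It follows that $\bar A_w(x,x)+2h(x,w)Bx$ is $L$-periodic. Its inner product with $x$ has the polar part
\[ \kappa_H\left(\alpha(x)|\alpha(x)|^2-\tfrac{2}{n+1}\alpha(x)|x|^2\right)\big/\big(\alpha(w)-a\big) \]
along $H$. Take the antiholomorphic derivative in the direction $x$, in the sense of distributions. The mean of the result over $W/L$ is zero. Since $\partial_{\bar\zeta}\,\zeta^{-1}$ is $\pi$ times the Dirac measure, this is Equation \ref{residue}.
\end{proof}

\section{Cone metrics}

In this section we integrate a Dunkl form $A$ of weight $\kappa$. We need two classical results.

\begin{thm}[Weyl, see \cite{Eastwood}]\label{weyl}
Let $\nabla$ be a torsion free holomorphic connection in dimension $n\geq3$. The totally traceless part of its curvature depends only on $[\nabla-D]$. If it vanishes, there are local biholomorphisms $F$ to $\mathbb{P}^n$ with $[\nabla-F^\ast D]=0$. If moreover the Ricci tensor is symmetric, then $F=[u_0:\cdots:u_n]$ for a basis of solutions of
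\begin{equation}\label{system}
\nabla du+\tfrac{1}{n-1}\Ric\cdot u=0.
\end{equation}
\end{thm}

\begin{thm}[Weil \cite{Weil}, Garland and Raghunathan \cite{GR}]\label{rigid}
For a lattice $\Gamma<PU(n,1)$ with $n\geq2$ we have $H^1(\Gamma,\mathfrak{sl}_{n+1}(\C))=0$.
\end{thm}

\subsection{Flatness}

Choose unit ball coordinates centered at $z\in\B$. The stabilizer $\Gamma_z$ acts linearly, and for $H\ni z$ we take $\phi_H$ linear and $\nu_H$ constant. Write $A=\sum_{H\ni z}\kappa_H[\omega_H]+C$ and put
\[ \nabla^z=D-\sum_{H\ni z}\kappa_H\omega_H-C. \]
This connection is torsion free and $\Gamma_z$-invariant, and $[D-\nabla^z]=A$. It has the parallel volume form
\begin{equation}\label{wronskian}
\prod_{H\ni z}\phi_H^{-\kappa_H}\,dz_1\wedge\cdots\wedge dz_n,
\end{equation}
so its Ricci tensor is symmetric.

\begin{prop}\label{flat}
The curvature of $\nabla^z$ is holomorphic near $z$. The form $A$ is the Schwarzian derivative of a multivalued local biholomorphism $F:\B^\circ\to\mathbb{P}V$.
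\end{prop}
\begin{proof}
Consider a general point of $H=\{z_1=0\}$ near $z$. There $\nabla^z$ is the sum of the flat connection $D-\kappa_H\omega_H$ and a holomorphic form $\sum C_jdz_j$ that is invariant under the reflections in $H$. Let $\pi_H$ be the projection on $\partial_1$. The only possible pole of the curvature comes from
\[ z_1^{-1}dz_1\wedge\sum_{j\geq2}(\pi_HC_j-C_j\pi_H)\,dz_j. \]
The entries of these commutators transform by nontrivial characters under the reflections, so they vanish on $H$. The first claim now follows from Hartogs' theorem. The totally traceless parts of the curvatures glue to an invariant holomorphic section of $\Omega^{\otimes3}\otimes T$. It is zero by Proposition \ref{vanishing}, and Theorem \ref{weyl} applies.
\end{proof}

For the vector $Y=(u,\partial_1u,\ldots,\partial_nu)$ the system (\ref{system}) for $\nabla^z$ takes the form
\begin{equation}\label{jets}
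dY=\Big(-\sum_{H\ni z}\kappa_H\pi_H\frac{d\phi_H}{\phi_H}+\text{holomorphic}\Big)Y,
\end{equation}
where $\pi_H$ now projects on the derivative normal to $H$. Its Wronskian is the form (\ref{wronskian}).

Let $\Pi$ be the orbifold fundamental group of $\Gamma\backslash\B^\circ$ and let $\rho:\Pi\to PGL(V)$ be the holonomy of $F$. A meridian $\mu_H\in\Pi$ is a turn through $2\pi/m_H$ around $H$. The group $\Pi$ is finitely generated, and the kernel of $\Pi\to\Gamma$ is normally generated by the elements $\mu_H^{m_H}$.

\begin{lem}\label{local}
Suppose that $|\kappa_H|<1$. At a point of $H$ that lies on no other mirror, $F$ is projectively equivalent to (\ref{cone}), in coordinates that depend continuously on $A$. The meridian acts on the solutions of (\ref{jets}) as a complex reflection with eigenvalue $\e((1-\kappa_H)/m_H)\neq1$.
\end{lem}
\begin{proof}
The eigenvalues of the residue do not differ by a nonzero integer. So there is a fundamental matrix $G\,z_1^{-\kappa_H\pi_H}$, with $G$ holomorphic, equal to $1$ at the given point, and analytic in $A$ \cite{Deligne}. Its columns give $n$ holomorphic solutions $u_0,u_2,\ldots,u_n$ whose jets along $H$ are independent, and one further solution $u_1$. By uniqueness the holomorphic solutions are invariant under the reflections in $H$, and $u_1$ is $z_1^{1-\kappa_H}$ times a unit. Now put $x_1=(u_1/u_0)^{1/(1-\kappa_H)}$ and $x_j=u_j/u_0$.
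\end{proof}

\subsection{The Hermitian form}

\begin{lem}\label{unitary}
For small $A$ we can choose $F$ so that $\rho$ takes values in $PU(V)$, and so that $F$ tends to the inclusion of $\B^\circ$ as $A\to0$.
\end{lem}
\begin{proof}
First normalize $F$ by initial conditions at a base point. Then $\rho$ is analytic in $A$, and equals the projection $\rho_0:\Pi\to\Gamma$ for $A=0$. Let $\iota$ be the antiholomorphic involution of $PGL(V)$ that fixes $PU(V)$. We claim that $\iota\rho$ is conjugate to $\rho$ by an element $g$ that tends to $1$ as $A\to0$.

Fix $k$ generators of $\Pi$, and a slice at $\rho_0$ transversal to the conjugation orbit in $PGL(V)^k$. Conjugate $\rho$ and $\iota\rho$ into this slice, and call the results $\rho'$ and $\rho''$. Suppose that their distance $\epsilon$ is nonzero along a sequence $A\to0$. Then a subsequence of the normalized differences converges to a nonzero cocycle $c$ on $\Pi$, tangent to the slice.

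The reflections $\rho'(\mu_H)$ and $\rho''(\mu_H)$ have the same eigenvalue, since it has modulus one. So they are conjugate by an element $1+O(\epsilon)$. Their $m_H$-th powers tend to $1$, and therefore differ by $o(\epsilon)$. This shows that $c(\mu_H^{m_H})=0$, so $c$ descends to $\Gamma$. By Theorem \ref{rigid} it is tangent to the orbit. This contradiction proves the claim.

The adjoint representation of $\rho_0$ is irreducible, and so is that of $\rho$ for small $A$. Hence $\rho$ has trivial centralizer, which gives $\iota(g)=g^{-1}$. The map $g^{1/2}F$ has the required properties.
\end{proof}

It remains to show that $F$ takes values in the ball. Let $X$ be the quotient of $\B$ by a torsion free subgroup of finite index in $\Gamma$. It has a projective compactification by finitely many points \cite{Mok}. We call a linear section of dimension one a \emph{good curve} if it is smooth, avoids the cusps, and meets the image of $\Hc$ transversally in smooth points. The good curves form a connected family. By Bertini's theorem they cover the complement in $X$ of the singular points of the image of $\Hc$.

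\begin{lem}\label{inside}
Suppose that all $|\kappa_H|<1$ and that $\rho$ takes values in $PU(V)$. If $F$ maps one good curve into $\B$, including its points on the mirrors, then $F$ is the developing map of a cone metric. This metric has finite volume on $\Gamma\backslash\B^\circ$.
\end{lem}
\begin{proof}
By Lemma \ref{local} the good curves that are mapped into $\B$ form an open set. A limit of such curves is mapped into the closed ball. In unit ball coordinates $|F|^2$ is locally a nonconstant subharmonic function on it. This holds also at a point on a mirror: there the fixed hyperplane of $\rho(\mu_H)$ meets $\B$, so we can take it to be a coordinate hyperplane. By the maximum principle the limit curve is mapped into $\B$.

So all good curves are mapped into $\B$, and Lemma \ref{local} gives the form (\ref{cone}). In a normal crossing compactification the Schwarz lemma bounds the metric by a multiple of the Poincar\'e metric of a punctured polydisc. Hence the volume is finite.
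\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
The first statement is Lemma \ref{schwarzian}. For small $\kappa\in K(\Gamma)$ the Dunkl form is small, as it depends linearly on $\kappa$. By Lemmas \ref{local} and \ref{unitary} a fixed good curve is then mapped into $\B$, and Lemma \ref{inside} gives a cone metric. A second cone metric of weight $\kappa$ has the same Schwarzian derivative, so it comes from a second Hermitian form preserved by $\rho$ up to scalars. Since $\rho$ has trivial centralizer the two forms are proportional.
\end{proof}

\begin{cor}\label{real}
Let $\chi$ be an antiunitary involution that normalizes $\Gamma$ and preserves a small weight $\kappa\in K(\Gamma)$. Then the cone metric of weight $\kappa$ restricts to a real hyperbolic metric on $\B^\chi\cap\B^\circ$.
\end{cor}
\begin{proof}
By uniqueness $\chi$ is an antiholomorphic isometry of the cone metric. So its fixed point set develops into real balls.
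\end{proof}

\section{Modular forms}

The lift below is a singular theta lift in the spirit of Borcherds \cite{Borcherds}. The relation between its kernel and a theta series is analogous to that for Kudla's Green functions \cite{Kudla}, with local coefficients as in \cite{FM}. We need the following special case of a known transformation law.

\begin{thm}[Borcherds \cite{Borcherds}, Thm. 4.1]\label{theta}
Write $\lambda=(\lambda_0,\mu)\in\C\oplus\C^n$ with $Q(\lambda)=|\mu|^2-|\lambda_0|^2$, and put $\Delta=\sum\partial_{\mu_j}\partial_{\bar\mu_j}$ and $v=\Imag\tau$. For a homogeneous polynomial $p(\mu,\bar\mu)$ of degree $d$ the series
\[ v\sum_\lambda\left(e^{-\Delta/4\pi v}p\right)(\mu)\,e^{-4\pi v|\lambda_0|^2}\,\e(Q(\lambda)\tau), \]
taken over the cosets of $\Lambda$ in $\Lambda'$, transform with weight $n-1+d$ for the Weil representation.
\end{thm}

\subsection{The lift}

We identify the tangent space at $[z]\in\B$ with $V/\C z$. Let $\lambda_z$ be the projection of $\lambda$ on $z^\perp$, and put $a_\lambda=-|h(z,\lambda)|^2/h(z,z)$. The expression
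\[ K_\lambda(v)=\frac{[\,h(\cdot,\lambda_z)^2\otimes\lambda\,]}{h(z,\lambda)}\,e^{-4\pi va_\lambda} \]
defines a smooth section of $\Sym^2\Omega\otimes T$ away from $\lambda^\perp$. If $Q(\lambda)>0$ then near $H=\lambda^\perp$ it differs from $Q(\lambda)[\omega_H]$ by a bounded section. Let $f_\lambda=\sum_mc(\lambda,m)\e(m\tau)$ be the components of $f$, and let $\gamma$ be the arc of the unit circle from $\e(\frac13)$ to $\e(\frac16)$. Theorem \ref{lift} follows from the next proposition.

\begin{prop}
If $f$ is reflective of weight $-1-n$, then
\[ A=\sum_{0\neq\lambda\in\Lambda'}A_\lambda, \qquad A_\lambda=\int_\gamma f_\lambda(\tau)\,K_\lambda(\Imag\tau)\,\e(Q(\lambda)\tau)\,d\tau \]
is a Dunkl form with the weight given in Theorem \ref{lift}.
\end{prop}
\begin{proof}
The end points of $\gamma$ differ by $1$, so $\int_\gamma f_\lambda\e(Q(\lambda)\tau)d\tau=c(\lambda,-Q(\lambda))$. Therefore
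\begin{equation}\label{split}
A_\lambda=c(\lambda,-Q(\lambda))K_\lambda(0)+\int_\gamma f_\lambda\,\big(K_\lambda(v)-K_\lambda(0)\big)\,\e(Q(\lambda)\tau)\,d\tau.
\end{equation}
The last integral is smooth on $\B$, because $h(z,\lambda)$ divides $a_\lambda$.

On a compact subset of $\B$ the form $N=Q(\lambda)+2a_\lambda$ is uniformly positive definite. Where $a_\lambda\geq1$, the definition shows that $A_\lambda$ and its derivatives are $O(e^{-\epsilon N})$ for some $\epsilon>0$. Where $a_\lambda\leq1$ we have $Q(\lambda)\geq N-2$. So for all but finitely many $\lambda$ the first term of (\ref{split}) vanishes and the second obeys the same bound. Hence $A$ is an invariant smooth section on $\B^\circ$, and $A-\kappa_H[\omega_H]$ is bounded near a general point of $H$. It remains to prove that $\bar\partial A=0$.

We compute at $\zeta=0$ in the chart $z=(1,\zeta)$. Let $P(\mu,\bar\mu)=[\bar\mu\otimes\bar\mu\otimes\mu]$. To first order in $\bar\zeta$, with $\zeta=0$, we have
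\[ h(z,\lambda)=-\bar\lambda_0,\qquad h(\xi,\lambda_z)=\xi\cdot(\bar\mu-\bar\lambda_0\bar\zeta),\qquad a_\lambda=|\lambda_0|^2-\bar\lambda_0\,\mu\cdot\bar\zeta. \]
This gives
\[ \partial_{\bar\zeta_l}K_\lambda(v)=\left(\partial_{\bar\mu_l}P-4\pi v\mu_lP\right)e^{-4\pi v|\lambda_0|^2}. \]
The entries of $P$ are harmonic, since $\Delta(\bar\mu\otimes\bar\mu\otimes\mu)$ has zero traceless part. So the expression in parentheses equals $-4\pi v\,e^{-\Delta/4\pi v}(\mu_lP)$. By Theorem \ref{theta} with $d=4$ we get $\partial_{\bar\zeta_l}A=\int_\gamma\Phi(\tau)d\tau$, where $\Phi$ transforms with weight $(-1-n)+(n+3)=2$ under $SL_2(\Z)$. The map $\tau\mapsto-1/\tau$ preserves $\Phi\,d\tau$ and reverses $\gamma$, so the integral is zero.
\end{proof}

\subsection{Examples}

Suppose that $\Lambda$ has level $N=2$ or $3$. A weakly holomorphic form $g$ of weight $-1-n$ for $\Gamma_1(N)$ induces a form $f$, by placing $g$ in the zero component and summing over $\Gamma_0(N)\backslash SL_2(\Z)$ as in \cite{BorcherdsRefl}. The component $f_\lambda$ consists of $g$ if $\lambda\in\Lambda$, plus a fixed multiple of the terms of $\tau^{n+1}g(-1/\tau)$ with exponent in $\Z-Q(\lambda)$. This form is fixed by $U(\Lambda)$, and it has real coefficients in the cases below. The first and the last example prove Theorem \ref{examples}.

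\subsubsection*{The unimodular Eisenstein lattices}

Let $\Lambda=\Eis^{n,1}$ and $\Gamma=PU(\Lambda)$, so that $\Lambda'=\Lambda/\sqrt{-3}$. A primitive vector $r$ satisfies $h(\Lambda,r)=\Eis$. So $r^\perp$ is a mirror precisely if $r$ has norm $1$ or $2$. These are the short and the long roots, with $m_H=6$ and $m_H=2$ respectively.

An indefinite Eisenstein lattice is determined by its genus \cite{Shimura}. The genus of $r^\perp$ depends only on the norm of the root $r$, and the gluing of $r^\perp$ to $\Eis r$ is unique up to a unit. So there are two orbits of mirrors, and a weight is a pair $(\kappa_s,\kappa_l)$.

\begin{prop}\label{picard}
If $3\leq n\leq8$ then $K(\Gamma)$ is the line $\kappa_s=3(4-n)\kappa_l$. If $n\geq9$ then $K(\Gamma)=0$.
\end{prop}
\begin{proof}
Let $\vartheta=\sum_{x\in\Eis}\e(|x|^2\tau)$. For $n\leq8$ we take
\[ g=\vartheta(\tau)^{8-n}\,\eta(\tau)^{-15}\,\eta(3\tau)^{-3}. \]
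Its expansions at $\infty$ and $0$ start with the exponents $-1$ and $-\frac23$. So the principal part of $f$ involves only $\lambda\in\Lambda$ of norm $1$ and $\lambda\in\Lambda'$ of norm $\frac13$ or $\frac23$. All of these are proportional to roots. Thus $f$ is reflective and gives a weight with $\kappa_l=4c(\lambda,-\frac23)\neq0$.

For the upper bound, note that $\Lambda$ is the sum of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and any positive definite unimodular lattice $\Eis^m\oplus J$ of rank $n-1$, where we take $J$ without short roots. At the corresponding cusp the mirrors are given by $h(w,r)\in\Eis$, with $r$ a root of $\Eis^m$ or of $J$. Their density is $2h(r,r)/\sqrt3$. For $x\in\C^m$ we find
\begin{equation}\label{quartic}
\begin{aligned}
\tfrac{\sqrt3}{2}R(x)&=\kappa_s\sum_j|x_j|^4+\tfrac12\kappa_l\sum_{j<k}\sum_{u^6=1}|x_j-ux_k|^4\\
&=6\kappa_l|x|^4+\big(\kappa_s+3(m-3)\kappa_l\big)\sum_j|x_j|^4.
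\end{aligned}
\end{equation}
If $m\geq2$ then Proposition \ref{cusptest} gives $\kappa_s=3(3-m)\kappa_l$. We can always take $J=0$ and $m=n-1$. For $n\geq9$ we can also take for $J$ the Coxeter--Todd lattice, which is unimodular of rank six without short roots \cite{Feit}. Then $m=n-7$, and the two equations force $\kappa=0$.
\end{proof}

\subsubsection*{Some Gaussian lattices}

Let $\Lambda$ be the sum of $\frac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $k$ copies of the root lattice $D_4$ with its Gaussian structure. Then $n=2k+1$, the level is two, and $(1+i)\Lambda'\subset\Lambda$. Every vector of norm $1$ in $\Lambda$ defines a mirror, and hence so does every vector of norm $\frac12$ in $\Lambda'$. For $k=1,2,3$ the form
\[ g=\vartheta_{D_4}(\tau)^{3-k}\,\eta(\tau)^{-8}\,\eta(2\tau)^{-8} \]
has leading exponents $-1$ and $-\frac12$. So $f$ is reflective, and it gives weight $4$ to the mirror of a vector of norm $1$ in the first summand. These ball quotients of dimension $3$, $5$ and $7$ therefore deform.

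\subsubsection*{The Gaussian lattice of plane quartics}

Up to the sign of the form, Kondo's lattice is $\Lambda=\Lambda_2\oplus\Lambda_2\oplus(2)\oplus\Lambda_{1,1}$ with
\[ \Lambda_2=\begin{pmatrix}2&-1-i\\-1+i&2\end{pmatrix},\qquad \Lambda_{1,1}=\begin{pmatrix}0&1+i\\1-i&0\end{pmatrix}, \]
see \cite{HR}. Its roots are the vectors of norm $2$. They form two orbits, nodal and hyperelliptic, and the moduli space of smooth quartics is the quotient of the complement of their mirrors \cite{Kondo}. So a cone metric on this space has two weights $\kappa_n$ and $\kappa_h$. The generator $r$ of the summand $(2)$ is hyperelliptic, and it satisfies $h(\Lambda,r)=2\Z[i]$.

\begin{prop}
Every cone metric on the moduli space of smooth plane quartics is Kondo's metric.
\end{prop}
\begin{proof}
Take a primitive isotropic $e\in\Lambda_{1,1}$. The roots orthogonal to $e$ are $r+ae$, with $r$ a root in one of the first three summands. For unit vectors $x_1,x_2,x_3$ in the complex spans of these summands we get $R(\sum y_jx_j)=\sum c_j|y_j|^4$. Divisibility by $\sum|y_j|^2$ gives $c_j+c_k=0$ for $j\neq k$, so all $c_j$ vanish.

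For $r\in\Lambda_2$ we have $1+i\in h(\Lambda,r+ae)$, so these roots are nodal. Hence $c_1$ is a positive multiple of $\kappa_n$, and $\kappa_n=0$. Then $c_3$ is a positive multiple of $\kappa_h$, and $\kappa_h=0$. Now use the uniqueness in Theorem \ref{linear}.
\end{proof}

\section{Cubic surfaces}

From now on $\Lambda=\Eis^{4,1}$ and $\Gamma=PU(\Lambda)$.

\begin{thm}[Allcock, Carlson and Toledo \cite{ACT}]
The moduli space of stable cubic surfaces is isomorphic to $\Gamma\backslash\B$. The short mirrors give the nodal divisor and the long mirrors give the Eckardt divisor. In particular $\M^\circ=\Gamma\backslash\B^\circ$.
\end{thm}

By Proposition \ref{picard} there is for each $t$ a Dunkl form with $\kappa_s=0$ and $\kappa_l=t$. We write $F_t$ and $\rho_t$ for its developing map and holonomy, chosen to be analytic in $t$.

\subsection{The strata of the mirror arrangement}

The reflections in the mirrors through a point of $\B$ generate a finite reflection group. For an irreducible factor $G$ of rank $r$ we put $\kappa_G=\frac1r\sum\kappa_H$, the sum being over its mirrors. By Schur's lemma $\sum\kappa_H\pi_H=\kappa_G\pi_G$, where $\pi_G$ is the projection on the normal space of their intersection. We call this intersection a stratum of type $G$.

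\begin{table}[h]
\centering
\[
\begin{array}{llll}
\toprule
G & \text{rank} & \text{long mirrors} & \kappa_G\text{ for }t=\frac13\\
\midrule
W(A_r) & r\leq4 & r(r+1)/2 & (r+1)/6\\
G(3,3,3) & 3 & 9 & 1\\
G(3,3,4) & 4 & 18 & 3/2\\
G(6,1,r) & r\leq4 & 3r(r-1) & r-1\\
\bottomrule
\end{array}
\]
\caption{The irreducible strata of the mirror arrangement of $\Eis^{4,1}$.}
\label{strata}
\end{table}

\begin{lem}
Every irreducible factor occurs in Table \ref{strata}. At most one factor contains short roots.
\end{lem}
\begin{proof}
The short roots of a positive definite lattice span an orthogonal summand $\Eis^r$. It gives one factor $G(6,1,r)$. In any other factor two nonproportional long roots have $|h(r,r')|\leq1$. Indeed, if $|h(r,r')|^2=3$ they span a unimodular lattice, and definite unimodular lattices of rank at most five are standard \cite{Feit}. So the products of two reflections have order at most three. By \cite{ST} this leaves the groups in the table and $W(D_4)$.

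The discriminant module $(\Eis/2)^2$ of $D_4\otimes\Eis$ is not cyclic, so this lattice is not primitive in $\Lambda$. Its saturation is unimodular and contains short roots. This excludes $W(D_4)$.
\end{proof}

The Clebsch, Fermat and Cayley surfaces give points of type $W(A_4)$, $G(3,3,4)$ and $G(6,1,4)$ respectively \cite{ACT}, and we name points of these types accordingly.

\subsection{The family of metrics}

\begin{prop}\label{family}
For $0\leq t\leq\frac13$ the map $F_t$ is the developing map of a cone metric.
\end{prop}
\begin{proof}
Lift the images of generators of $\Pi$ analytically to $SL(V)$. Invariance of a Hermitian form is a system of linear equations with coefficients analytic in $t$. For small $t$ the solutions form a line. So there is an analytic family $h_t\neq0$ of invariant forms on $[0,\frac13]$ with $h_0=h$.

Call $t$ admissible if $h_t$ has signature $(4,1)$ and $F_t$ maps the good curves into its ball. This condition is open by Lemmas \ref{local} and \ref{inside}. Suppose that it holds on $[0,t)$ with $0<t\leq\frac13$. Then $h_t(F_t,F_t)\leq0$. If $h_t$ is nondegenerate, the roots of the meridians remain positive, and the maximum principle shows as in Lemma \ref{inside} that $t$ is admissible.

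We claim that $\rho_t$ preserves no hyperplane. Otherwise use affine coordinates on the complement of this hyperplane. The Jacobian of $F_t$ is then a multivalued section of the canonical bundle of $X$ with constant multipliers. On a general good curve $C$ the sum of its local exponents is $K_X\cdot C>0$. But by Lemma \ref{local} the mirrors contribute $-t$ or $0$, and the preimage of the hyperplane contributes only negative exponents. This proves the claim.

Now consider a Clebsch point. Its local braid group acts through the Hecke algebra of $S_5$ with parameter $\e(-t/2)$, which is semisimple for $0\leq t<\frac25$. So, as for $t=0$, the space $V$ is the $h_t$-orthogonal sum of irreducible submodules $V_1$ and $V_4$ of dimension $1$ and $4$. A nonzero radical of $h_t$ is one of these. By the claim it is not $V_4$. If it is $V_1$, then $h_t$ is positive definite on $V_4$ by continuity. This contradicts $h_t(F_t,F_t)\leq0$, since $F_t$ is an open map.
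\end{proof}

\subsection{The Schwarz conditions}

We fix $t=\frac13$ and write $F=F_t$, regarded as a map to $\B$. Following the method of \cite{DM} and \cite{CHL} we examine $F$ along the exceptional divisors of a blowup.

Let $G$ be a type of rank $r$ with $\kappa_G\geq1$. Put $d=6$ if $G=G(6,1,r)$ and $d=1$ otherwise, so that $G$ contains the scalar $\e(1/d)$. Blow up a stratum of type $G$, and let $x$ be the radial coordinate at a general point of the exceptional divisor. Let $\gamma_G$ be the holonomy of the turn from $x$ to $\e(1/d)x$.

\begin{lem}\label{exceptional}
\begin{enumerate}
\item If $\kappa_G=1$ then $\gamma_G$ is unipotent and nontrivial.
\item If $\kappa_G>1$ then $\gamma_G$ is semisimple. Its eigenvalues are $\e((1-\kappa_G)/d)$ and $1$, with multiplicities $r$ and $5-r$.
\item If $r=4$ and $x$ is replaced by the coordinate $x^{\kappa_G-1}$, then $F$ is a local biholomorphism at a general point of the exceptional divisor.
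\end{enumerate}
\end{lem}
\begin{proof}
Restrict (\ref{jets}) to a general normal line, and multiply the $r$ normal derivatives in $Y$ by $x$. We get a system $x\,dY/dx=M(x)Y$ with $M$ holomorphic. The matrix $M(0)$ is block triangular with scalar diagonal blocks $1-\kappa_G$ and $0$. By invariance $M$ is a function of $x^d$. For $\kappa_G>1$ the numbers $(1-\kappa_G)/d$ are $-\frac12$, $-\frac16$ and $-\frac13$. None is an integer, which proves the second statement. For $\kappa_G=1$ we see that $\gamma_G$ is unipotent.

The solutions $u$ are $O(|x|^{1-\kappa_G})$ up to a power of $\log|x|$. In coordinates on the blowup the Wronskian (\ref{wronskian}) has order $r-1-r\kappa_G$. The Jacobian of $F$ is the Wronskian divided by $u_0^5$. So along the line
\begin{equation}\label{jacobian}
|\Jac F|\geq c\,|x|^{(5-r)(\kappa_G-1)-1}\,\big|\log|x|\big|^{-N}
\end{equation}
for some $c>0$ and $N$.

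If $\kappa_G=1$ and $\gamma_G$ were trivial, the bounded map $F$ would extend holomorphically across $x=0$. This contradicts (\ref{jacobian}). If $r=4$, then $F$ is single valued in $x^{\kappa_G-1}$ by the second statement, so it extends holomorphically in this coordinate. By (\ref{jacobian}) its Jacobian in this coordinate decays at most logarithmically, and hence does not vanish on the divisor.
\end{proof}

The group $\Gamma$ has one cusp, with $W=\Eis^3\otimes\C$. The transvections $\lambda\mapsto\lambda+ic\,h(\lambda,e)e$ preserve $\Lambda$ precisely for $c\in\sqrt3\,\Z$, so $\ell=\sqrt3$.

\begin{lem}\label{cusp}
In the coordinates $(q,w)$ the map $F$ is a local biholomorphism at a general point of the divisor $q=0$.
\end{lem}
\begin{proof}
Equation \ref{quartic} gives $R=\frac{12}{\sqrt3}t|x|^4$, and similarly $\sum\kappa_\alpha|\alpha(x)|^2=\frac{24}{\sqrt3}t|x|^2$. By Equation \ref{residue} the endomorphism $B$ is the scalar
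\[ b=-\frac{6\pi t}{5\sqrt3}. \]
We use the system (\ref{system}) for $D-A$. Its Wronskian is $ds\wedge dw_1\wedge dw_2\wedge dw_3$. By Lemma \ref{koecher} it has a logarithmic pole along $q=0$, whose exponents are those of the system for $D-A_0$.

Since $A_0$ is traceless, Proposition \ref{cusptest} shows that $A_0(\partial_s,\partial_s)=-3b\,\partial_s$ and that $A_0(\partial_s,\cdot)$ has eigenvalues $-3b,b,b,b$. Hence $\Ric(\partial_s,\partial_s)=-\tr A_0(\partial_s,\cdot)^2=-12b^2$, and the solutions for $D-A_0$ satisfy
\[ \partial_s^2u=3b\,\partial_su+4b^2u. \]
The exponents are those of $e^{-bs}=q^{-1/5}$ and $e^{4bs}=q^{4/5}$. So the holonomy $\gamma$ around $q=0$ is projectively unipotent. As in (\ref{jacobian}) the Jacobian in the coordinates $(q,w)$ decays at most logarithmically. It remains to show that $\gamma$ is trivial.

The line $w=0$ is a stratum of type $G=G(6,1,3)$. Its local braid group is generated by three meridians, and these commute with $\gamma$. If $\gamma$ is nontrivial it has a unique fixed point on the boundary of $\B$, and the roots of the three meridians are orthogonal to this point. Their span contains the image of $\gamma_G-1$, which has dimension three. So the span is an eigenspace of $\gamma_G$ and is nondegenerate. Being orthogonal to an isotropic vector it is positive definite. Hence the local braid group fixes a point of $\B$. But it contains the nontrivial unipotent element belonging to a stratum of type $G(6,1,2)$, a contradiction.
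\end{proof}

\subsection{The second uniformization}

Let $\overline{\M}$ be the compact orbifold obtained from $\Gamma\backslash\B$ by blowing up the Fermat and Cayley points and adding the divisor $q=0$. Remove the strict transforms of the strata of type $G(6,1,2)$, $G(6,1,3)$ and $G(3,3,3)$, and call the remaining complex space $\M^+$.

\begin{lem}\label{charts}
Each point of $\M^+$ has a neighborhood that is the image of a finite map from a smooth chart on which $F$ is a biholomorphism onto an open subset of $\B$.
\end{lem}
\begin{proof}
The mirrors through a point of one of the three new divisors are those that contain a complex geodesic transversal to this divisor. So in all cases there are local coordinates in which the mirrors form the linear arrangement of a product of groups $W(A_r)$ and possibly $G(6,1,1)$. A new divisor, if present, is given by an invariant coordinate.

Replace the factor $W(A_r)$ by the group with the same diagram and generators of order three. For $r=1,2,3,4$ this is the cyclic group of order three, $G_4$, $G_{25}$ and $G_{32}$. The two groups have isomorphic orbit spaces, by an isomorphism that matches the discriminants \cite{OS}. In the direction normal to a new divisor we use the coordinate $x^{1/2}$, $x^2$ or $q$. The coordinate $x^2$ is allowed since $-1\in G(6,1,4)$.

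This gives a smooth chart on which $F$ has trivial monodromy around every divisor. So $F$ is single valued and bounded, and it extends holomorphically. By Lemmas \ref{local}, \ref{exceptional} and \ref{cusp} its Jacobian has no zeros in codimension one, and hence none at all.
\end{proof}

Let $\Gamma^\natural=\rho(\Pi)$. Inverting the branches of $F$ on these charts gives germs of holomorphic maps from $\B$ to $\M^+$. These germs form a connected Hausdorff manifold $\mathcal{Y}$ with an action of $\Gamma^\natural$. It has an equivariant local biholomorphism $\mathcal{Y}\to\B$ and an invariant evaluation map $\mathcal{Y}\to\M^+$. Let $Z\subset\B$ be the union of those fixed point sets of elements of $\Gamma^\natural$ that have complex codimension at least two.

\begin{lem}\label{lifting}
Every polygonal path in $\B-Z$ lifts to $\mathcal{Y}$, from any given lift of its initial point.
\end{lem}
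\begin{proof}
Suppose that the path lifts except possibly at its end point $z$. If the evaluation of the lift accumulates at a point of $\M^+$, then Lemma \ref{charts} extends the lift to $z$. We exclude the other possibilities.

Blow up in $\overline{\M}$ the strata of type $G(6,1,3)$, with exceptional divisor $E$. The strata of type $G(6,1,2)$ and $G(3,3,3)$ are now pairwise disjoint in the orbifold charts. Blow them up as well, with exceptional divisor $P$. At a point of $E-P$ the construction of Lemma \ref{charts} still gives a chart on which $F$ is holomorphic, as $\gamma_G$ has finite order. By the maximum principle its values lie in $\B$.

Let $U$ be a closed tubular neighborhood of $P$. The turn around $P$ is central in the local fundamental groups. So it assigns to each germ over $U$ a unipotent element $\gamma\neq1$ of $\Gamma^\natural$, in a locally constant way. Let $\delta$ be the distance by which $\gamma$ moves the base point of the germ. This defines a continuous positive function on $U-P$. It has a positive minimum $\delta_0$ on $\partial U$, and by the Schwarz lemma for punctured discs it tends to zero along $P$.

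Suppose that the lift accumulates at $P$. At some moment $\delta<\delta_0/2$, while the remaining length of the path is less than $\delta_0/4$. Since $\delta$ is $2$-Lipschitz the lift stays over $U$ from then on, with constant $\gamma$. This gives $\gamma z=z$, which is impossible.

Suppose finally that the lift accumulates only on $E-P$. It then ends in a tubular neighborhood of $E$, and in the same way $z$ is fixed by the holonomy of the turn around $E$. By Lemma \ref{exceptional} this element has eigenspaces of dimension three and two. So $z\in Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cubic}]
The family of metrics is given by Proposition \ref{family}. Let $t=\frac13$. In the unit ball $Z$ is a countable union of affine subspaces of real codimension at least four. So a general polygonal path avoids $Z$, and so does the cone from a general point over a polygonal loop in $\B-Z$.

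If $\mathcal{Y}\to\B$ were not injective, there would be two points of $\mathcal{Y}$ over one point of $\B-Z$, joined by the lift of such a loop. By Lemma \ref{lifting} and the monodromy theorem, applied to the cone, these two points coincide. Hence $\mathcal{Y}$ is an open subset of $\B$, and by Lemma \ref{lifting} its complement has measure zero.

The map $\mathcal{Y}\to\M^+$ is $\Gamma^\natural$-invariant, and it is injective near a general point. So $\Gamma^\natural$ is discrete. This map also gives a left inverse of the open map $\M^\circ\to\Gamma^\natural\backslash\B$ induced by $F$. The latter is therefore an open embedding, and its image has full measure. By Lemma \ref{inside} the volume is finite, so $\Gamma^\natural$ is a lattice.
\end{proof}

\begin{rmk}
The metrics of Proposition \ref{family} depend analytically on $t$, so the conclusion of Corollary \ref{real} holds on the whole interval. Away from the Eckardt locus, each of the five components of the moduli space of smooth real cubic surfaces thus carries a family of real hyperbolic metrics that starts at the metric of \cite{ACTreal}.
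\end{rmk}

\begin{rmk}
We have not identified the lattice $\Gamma^\natural$. We expect it to be arithmetic over $\Eis$, and it would be interesting to find a geometric construction whose periods give $F$. We also do not know whether every Dunkl form for a congruence subgroup of $PU(\Lambda)$ is the lift of a modular form, as it is in the cases of Theorem \ref{examples}.
\end{rmk}

\end{document}
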